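\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^{N-1}}
\newcommand{\HH}{\mathcal H}
\newcommand{\D}{\mathcal D}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title{\bf Symmetrization for fractional Laplacians of order larger than two and the Faber--Krahn inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The proofs of the Faber--Krahn inequality for the restricted fractional Laplacian $(-\Delta)^{\sigma/2}$, $0<\sigma<2$, rest on the maximum principle or on the P\'olya--Szeg\H{o} inequality. Both are lost when $\sigma>2$. We prove that the Faber--Krahn inequality nevertheless holds for every real $\sigma>2$ in dimensions $N\ge\sigma+1$, and in every dimension $N\ge2$ when $2<\sigma\le 11/5$. Balls are the only optimal sets, and the same is true for all the subcritical Sobolev constants. The method of level sets is replaced by a pointwise comparison for radial functions and an averaging over maps of the angular variable. Optimal decay estimates for fractional filtration equations follow.
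\end{abstract}

\section{Introduction}

This paper deals with isoperimetric properties of the fractional Laplacian $(-\Delta)^{\sigma/2}$ of order $\sigma>2$. For $0<\sigma<2$, Sire, V\'azquez and Volzone \cite{SVV} developed a symmetrization theory for the restricted version of this operator. They derived from it the Faber--Krahn inequality (FKI), which says that balls have the lowest first eigenvalue among sets of given volume. We want to take the inequality beyond $\sigma=2$, where the tools of that theory are no longer available. We first fix the operator and recall what is known.

\medskip\noindent{\sc The restricted fractional Laplacian.}
Throughout the paper $s=\sigma/2$, the Fourier transform is unitary, and
\[
[u]_s^2=\int_{\R^N}|\xi|^{2s}|\hat u(\xi)|^2\,d\xi,\qquad S(u)=\{x\in\R^N:u(x)\ne0\}.
\]
Let $\Omega\subset\R^N$ be measurable, $0<|\Omega|<\infty$, and let $\HH(\Omega)$ be the space of real functions in $H^s(\R^N)$ that vanish a.e.\ outside $\Omega$. The restricted fractional Laplacian $\mathcal L$ is the operator of the form $[\,\cdot\,]_s^2$ on $\HH(\Omega)$. We consider the constants
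\begin{equation}\label{Lq}
\Lambda_q(\Omega)=\inf_{0\ne u\in\HH(\Omega)}\frac{[u]_s^2}{\|u\|_q^2},\qquad 1\le q<q_*,
\end{equation}
where $q_*=2N/(N-\sigma)$ if $N>\sigma$ and $q_*=\infty$ otherwise. Thus $\Lambda_2(\Omega)$ is the first eigenvalue of $\mathcal L$. If $\Omega$ is open one may prefer the closure of $C_c^\infty(\Omega)$ to $\HH(\Omega)$. That can only raise \eqref{Lq} and changes nothing for a ball, so our inequalities hold for both choices.

\medskip\noindent{\sc Symmetrization for orders below two.}
For $\sigma<2$ the FKI can be obtained from rearrangement inequalities for the stable process \cite{BLM}, from the fractional P\'olya--Szeg\H{o} inequality \cite{AlL}, or from the concentration comparison of \cite{dBV,SVV}. Its sharp quantitative form appears in \cite{GNR}. All these arguments use the positivity of the jump kernel, which in particular makes $[\,|u|\,]_s\le[u]_s$.

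\medskip\noindent{\sc Orders above two.}
For $2<\sigma<3$ the last inequality is reversed \cite{MN}, and for larger orders $|u|$ need not have finite energy. The closest earlier work is that of Abatangelo and Jarohs \cite{AJ}. They show that the polarization and P\'olya--Szeg\H{o} inequalities fail for higher orders and that first eigenfunctions may change sign. They also prove the FKI for all orders in dimension $N=1$. We have found no proof in the literature for any nonlocal order $\sigma>2$ in any dimension $N\ge2$.

The local case $\sigma=4$ is Rayleigh's problem for the clamped plate. It was solved for $N=2,3$ in \cite{Nad,AB}, and the preprints \cite{DSZ,Sur} treat $N=4,5$. Those proofs depend on the local nature of $\Delta^2$ and on the Bessel functions that solve the problem in a ball. Neither is at our disposal for general $\sigma$.

\medskip\noindent{\sc Symmetry without rearrangements.}
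We borrow several ideas from other settings. Averaging a second variation over the conformal fields of a sphere is due to Lawson and Simons \cite{LS} and Xin \cite{Xin}. Frank and Lieb \cite{FL} combined a second variation with a centre of mass condition to identify optimizers without rearranging them. Cutting a minimizer into pieces of equal mass and reflecting them is the method of Lopes \cite{Lo}, used for nonlocal energies in \cite{LM}. The representation of radial energies by a one-sided fractional derivative belongs to the classical theory of Erd\'elyi--Kober operators \cite{Sn}.

\section{Outline of results of the present paper}

\noindent{\sc The Faber--Krahn inequality.}
Assume that $\sigma>2$ and that
\begin{equation}\label{range}
N\ge\sigma+1,\qquad\text{or}\qquad N\ge2\ \text{ and }\ \sigma\le\tfrac{11}5 .
\end{equation}
Our main result, Theorem \ref{FK}, is the following.

\smallskip
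{\sl If $\Omega^\#$ is a ball with the measure of $\Omega$, then $\Lambda_q(\Omega)\ge\Lambda_q(\Omega^\#)$ for all $1\le q<q_*$, and equality forces $\Omega$ to be a ball up to a null set.}

\smallskip
No regularity of $\Omega$ and no sign condition on its eigenfunctions are assumed. Our concern is with the nonlocal orders, but the proof does not exclude $\sigma=4,6,\dots$ We do not reach all pairs $(N,\sigma)$; see Section \ref{comments}.

\medskip\noindent{\sc Radial comparison.}
In Section \ref{exist} we minimize over sets and functions at the same time and obtain an extremal. In Section \ref{radial} we show that every radial function is dominated, after rearrangement, by a decreasing one with no more energy, supported in a ball of the same volume. This holds for all $\sigma>2$ and $N\ge2$.

\medskip\noindent{\sc Angular symmetrization.}
In Section \ref{angular} we prove that extremals are radial. We compose an extremal with a family of maps that change only the angular variable. On average these maps preserve the volume of the support and lower the energy, and a suitable choice of origin controls the $L^q$ norm. For $N\ge\sigma+1$ they are conformal maps of the sphere close to the identity. For $N=2,3$ they are far from the identity: they stretch a quadrant onto a half plane and reflect it.

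\medskip\noindent{\sc Preliminary material and notation.}
As in \cite{SVV}, $u^\#$ is the spherical decreasing rearrangement of $|u|$, and a function is \emph{rearranged} if it is nonnegative, radial and nonincreasing. For real $a,\tau$ and $z=a+i\tau$ we put
\begin{equation}\label{pQ}
p(a,\tau)=4^s\left|\frac{\Gamma(\frac{z+1+s}2)}{\Gamma(\frac{z+1-s}2)}\right|^2,\qquad
Q(a,\tau)=4^{s-1}\left|\frac{\Gamma(\frac{z+s}2)}{\Gamma(\frac{z+2-s}2)}\right|^2 ,
\end{equation}
and often omit $\tau$. The properties of these functions and two other technical facts are proved in the appendices.

\section{The variational problem}\label{exist}

From now on $N\ge2$, $s>1$ and $1\le q<q_*$. Put $\gamma=2s/N+2/q-1>0$ and
\begin{equation}\label{K}
K=\inf\left\{\frac{[u]_s^2\,|S(u)|^\gamma}{\|u\|_q^2}:\ 0\ne u\in H^s(\R^N),\ |S(u)|<\infty\right\}
=\inf_\Omega|\Omega|^\gamma\Lambda_q(\Omega).
\end{equation}
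The quotient is invariant under translations, dilations and multiplication by constants. A function attaining $K$ is called an \emph{extremal}. It is \emph{normalized} if $\|u\|_q=|S(u)|=1$.

Since $|\hat u|^2\le(2\pi)^{-N}|S(u)|\,\|u\|_2^2$, half of $\|u\|_2^2$ comes from frequencies $|\xi|\ge c\,|S(u)|^{-1/N}$. Hence
\begin{equation}\label{poinc}
\|u\|_2\le C\,|S(u)|^{s/N}[u]_s .
\end{equation}
The inequalities of Sobolev and H\"older now give $K>0$. Together with Rellich's theorem they also show that $\HH(\Omega)$ is compactly embedded in $L^q$, so $\Lambda_q(\Omega)$ is attained whenever it is finite.

\begin{proposition}\label{existence}
There is an extremal.
\end{proposition}

\begin{proof}
Let $u_n$ be a normalized minimizing sequence. It is bounded in $H^s$. If its $L^2$ norms on unit balls tended to zero uniformly, the lemma of Lions \cite[Lemma I.1]{Li} and $|S(u_n)|=1$ would give $u_n\to0$ in $L^2$, hence in $L^q$. After translations we may therefore assume that $u_n\to u\ne0$ weakly in $H^s$, in $L^q_{\rm loc}$ and a.e. Put $a=\|u\|_q^q$, $\alpha=|S(u)|\le1$ and $E=[u]_s^2$. Then $[u_n-u]_s^2\to K-E$.

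Fix a cutoff $0\le\chi\le1$ in $C_c^\infty(\R^N)$ with $\chi=1$ on $B_1$. Let $\chi_R=\chi(\cdot/R)$ and $w_n=(1-\chi_R)u_n$. The commutator of $(-\Delta)^{s/2}$ with $\chi_R$ is compact from $H^s$ to $L^2$. Therefore
\[
\limsup_n\,[w_n]_s\le(K-E)^{1/2}+[(1-\chi_R)u]_s .
\]
Moreover $\liminf\|w_n\|_q^q\ge1-a$ and, by Fatou's lemma, $\limsup|S(w_n)|\le1-|S(u)\cap B_R|$. We apply \eqref{K} to $u$ and to $w_n$, and let $n\to\infty$ and then $R\to\infty$:
\[
Ka^{2/q}\le E\alpha^\gamma,\qquad K(1-a)^{2/q}\le(K-E)(1-\alpha)^\gamma .
\]
Raise these inequalities to the power $1/(1+\gamma)$ and add. H\"older's inequality gives $a^\delta+(1-a)^\delta\le1$, where $\delta=2/(q(1+\gamma))<1$. Since $a>0$, we get $a=1$. As $E\le K$ and $\alpha\le1$, the function $u$ is an extremal.
\end{proof}

\section{Comparison result for radial functions}\label{radial}

A radial function may change sign and live on infinitely many annuli, which interact through the nonlocal energy. The next theorem removes both complications.

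\begin{theorem}[Radial comparison]\label{radthm}
Let $N\ge2$, $s>1$, and let $u\in H^s(\R^N)$ be radial with $|S(u)|=|B_R|$, $0<R<\infty$. There is a rearranged function $v\in\HH(B_R)$ such that
\[
u^\#\le v,\qquad [v]_s\le[u]_s .
\]
If $[v]_s=[u]_s$, then $S(u)=B_R$ up to a null set, $|u|\le v$, and $v>0$ in $B_R$.
\end{theorem}

Write $u(x)=U(|x|^2)$ and $s=n+\beta$, with $n\ge1$ an integer and $0\le\beta<1$. On $L^2(\varepsilon,\infty)$, $\varepsilon>0$, let $\D=-d/dy$, so that $-\D$ generates the translations $U\mapsto U(\cdot+h)$, $h\ge0$. For $0<\beta<1$ the closed operator $-\D^\beta$ generates the subordinated semigroup
\[
S_tU(y)=\int_0^\infty U(y+h)\,\eta_t(dh).
\]
Here $\eta_t$ is the probability measure with Laplace transform $e^{-t\lambda^\beta}$, and $\int_0^\infty\eta_t\,dt=h^{\beta-1}dh/\Gamma(\beta)$; see \cite{SSV}. The semigroup is positive and tends strongly to zero as $t\to\infty$. We put $\D^s=\D^\beta\D^n$. These operators only involve values to the right of $y$, so they do not depend on $\varepsilon$. We also write
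\[
I^\alpha W(y)=\frac1{\Gamma(\alpha)}\int_y^\infty(\zeta-y)^{\alpha-1}W(\zeta)\,d\zeta,\qquad\alpha>0 .
\]

\begin{lemma}\label{energy}
If $u\in H^s(\R^N)$ is radial, then $U$ is in the domain of $\D^s$ for every $\varepsilon>0$, and
\begin{equation}\label{abel}
[u]_s^2=c_s\int_0^\infty|\D^sU|^2\,y^{N/2+s-1}\,dy,\qquad c_s=2^{2s-1}|\Sp| .
\end{equation}
\end{lemma}

\begin{proof}
We have $\D^se^{-ay}=a^se^{-ay}$. On the pair $e^{-a|x|^2}$, $e^{-b|x|^2}$, the bilinear forms on both sides of \eqref{abel} take the value
\[
c_s\,\Gamma(N/2+s)\,(ab)^s(a+b)^{-N/2-s}.
\]
The same holds with $0,1,\dots,n$ in place of $s$. By uniqueness of the Laplace transform, Gaussians span a dense subspace of the radial functions in $H^s$. The weights are bounded below on $(\varepsilon,\infty)$ and $\D$, $\D^\beta$ are closed, so the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{radthm}]
Put $\phi=\D^nU$ and $V=\D^sU$. Let $A\subset(0,\infty)$ be the open set where the continuous functions $U,U',\dots,U^{(n-1)}$ do not all vanish. It coincides with $\{U\ne0\}$ up to a null set, and $\phi=0$ a.e.\ outside $A$. Its length is finite, because $\frac N2\int_Ay^{N/2-1}dy=R^N$ and $N\ge2$. We divide the argument into four steps.

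\smallskip
(i) \emph{The values of $V$ outside $A$ can be discarded.} We claim that, if $\beta>0$,
\begin{equation}\label{kato}
|\phi|\le I^\beta(\mathbf 1_A|V|)\quad\text{a.e.}
\end{equation}
By positivity, $|\phi|-S_t|\phi|\le\mathbf 1_A|\phi-S_t\phi|$. Divide by $t$, apply the positive operator $R_\lambda=\int_0^\infty e^{-\lambda t}S_t\,dt$, and let $t\to0$. We obtain
\[
|\phi|-\lambda R_\lambda|\phi|\le R_\lambda(\mathbf 1_A|V|)\le I^\beta(\mathbf 1_A|V|).
\]
Since $\lambda R_\lambda\to0$ strongly as $\lambda\to0$, this proves \eqref{kato}.

\smallskip
(ii) \emph{The gaps of $A$ can be discarded.} Let $d(y,\zeta)=|A\cap(y,\zeta)|$. We show that
\begin{equation}\label{point}
|U(y)|\le\frac1{\Gamma(s)}\int_{A\cap(y,\infty)}d(y,\zeta)^{s-1}|V(\zeta)|\,d\zeta .
\end{equation}
Let $y\in A$, and let $b$ be the right endpoint of its component. Taylor's formula at $b$ gives
\[
|U(y)|\le\frac1{\Gamma(n)}\int_y^b(z-y)^{n-1}|\phi(z)|\,dz .
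\]
If $\beta=0$ we are done. Otherwise we insert \eqref{kato} and exchange the integrals. For $y<z<\min\{b,\zeta\}$ we have $\zeta-z\ge d(y,\zeta)-(z-y)\ge0$. As $\beta<1$, writing $d=d(y,\zeta)$,
\[
\int_y^{\min\{b,\zeta\}}(z-y)^{n-1}(\zeta-z)^{\beta-1}dz\le\int_0^dh^{n-1}(d-h)^{\beta-1}dh=\frac{\Gamma(n)\Gamma(\beta)}{\Gamma(s)}\,d^{s-1}.
\]
This gives \eqref{point}.

\smallskip
(iii) \emph{Construction of $v$.} Define $\mu(y)\ge0$ by
\[
\mu(y)^{N/2}=\frac N2\int_{A\cap(0,y)}z^{N/2-1}\,dz .
\]
The map $\mu$ is one-to-one from $A$ onto almost all of $(0,R^2)$, and it preserves the measure $y^{N/2-1}dy$. Also $\mu(y)\le y$. On $A$ we have $\mu'=(y/\mu)^{N/2-1}\ge1$, whence $\mu(\zeta)-\mu(y)\ge d(y,\zeta)$.

Set $W(\mu(y))=|V(y)|$ for $y\in A$, and $W=0$ elsewhere. Then
\begin{equation}\label{WV}
\int_0^\infty W^2y^{N/2+s-1}dy=\int_AV^2\mu(y)^s\,y^{N/2-1}dy\le\int_0^\infty V^2y^{N/2+s-1}dy .
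\end{equation}
Let $v(x)=I^sW(|x|^2)$. It is rearranged, since $W\ge0$ and $s>1$. For $W$ in $C_c^\infty(0,R^2)$ such a function lies in $C_c^\infty(B_R)$, and $\D^sI^sW=W$. By approximation, using \eqref{abel} and \eqref{poinc}, our $v$ belongs to $\HH(B_R)$ and $[v]_s^2$ equals $c_s$ times the left side of \eqref{WV}. Thus $[v]_s\le[u]_s$. For $y\in A$, inequality \eqref{point} yields
\[
I^sW(\mu(y))=\frac1{\Gamma(s)}\int_{A\cap(y,\infty)}(\mu(\zeta)-\mu(y))^{s-1}|V(\zeta)|\,\mu'(\zeta)\,d\zeta\ge|U(y)| .
\]
Since $\mu$ preserves measure, $u^\#\le v$.

\smallskip
(iv) \emph{Equality.} If equality holds in \eqref{WV}, then $V=0$ a.e.\ outside $A$, and $\mu(y)=y$ a.e.\ on $\{V\ne0\}$. Let $y_1$ be the essential supremum of the latter set. Then $\mu(y_1)=y_1$, so $A$ contains almost all of $(0,y_1)$. By \eqref{point}, $U=0$ beyond $y_1$. Hence $y_1=R^2$ and $\mu$ is the identity on $(0,R^2)$. The last assertions follow.
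\end{proof}

\section{Symmetrization in the angular variable}\label{angular}

The purpose of this section is the following result.

\begin{theorem}\label{symm}
Under condition \eqref{range}, every extremal is radial about some point.
\end{theorem}

When $N\ge4$ the second alternative in \eqref{range} is contained in the first. So we need to consider two cases: $N\ge2s+1$, and $N\in\{2,3\}$ with $s\le11/10$.

\subsection{Dimensions $N\ge\sigma+1$: conformal maps of the sphere}

We use the classical diagonalization of the energy in polar coordinates \cite{Ya}. Let $0<s<N/2$ and $u\in H^s(\R^N)$, and put
\[
\tilde u(\tau,\theta)=(2\pi)^{-1/2}\int_0^\infty r^{N/2-s-i\tau}u(r\theta)\,\frac{dr}r,\qquad\theta\in\Sp .
\]
If $f_\ell$ denotes the component of $f$ in the spherical harmonics of degree $\ell$, then
\begin{equation}\label{mellin}
[u]_s^2=\int_\R\|\tilde u(\tau,\cdot)\|_\tau^2\,d\tau,\qquad
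\|f\|_\tau^2=\sum_{\ell\ge0}P_\ell(\tau)\|f_\ell\|_{L^2(\Sp)}^2,
\end{equation}
where $P_\ell(\tau)=p(\ell+N/2-1,\tau)$. By Stirling's formula $P_\ell(\tau)$ is comparable to $(1+\ell^2+\tau^2)^s$. Also $C_c^\infty(\R^N\setminus\{0\})$ is dense in $H^s$. Consequently, composition with a diffeomorphism of $\Sp$, acting on $\theta$ alone, is bounded on $H^s(\R^N)$.

For a unit vector $e$, let $X_e$ be the spherical gradient of $\theta\mapsto e\cdot\theta$ and let $\Phi_{t,e}$ be its flow, which consists of conformal maps. We put
\[
u_{t,e}(r\theta)=u(r\,\Phi_{t,e}(\theta)),
\]
and denote by $de$ the uniform probability measure on $\Sp$.

\begin{proposition}\label{moebius}
Let $s>1$ and $N\ge2s+1$. If $u\in H^s(\R^N)$ is not radial, then
\[
\liminf_{t\to0}\ \frac1{t^2}\Big([u]_s^2-\int[u_{t,e}]_s^2\,de\Big)>0 .
\]
\end{proposition}

\begin{proof}
(i) Fix $\tau$ and a smooth function $f$ on $\Sp$. Write $X_i=X_{e_i}$ for an orthonormal basis $(e_i)$. Since $\sum X_i^2=\Delta_{\Sp}$,
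\[
\frac12\sum_i\frac{d^2}{dt^2}\Big|_{t=0}\|f\circ\Phi_{t,e_i}\|_\tau^2=\sum_i\|X_if\|_\tau^2-\sum_\ell\ell(\ell+N-2)P_\ell\|f_\ell\|^2 .
\]
This quadratic form is invariant under $O(N)$, so it is diagonal with respect to $\ell$.

Let $f$ be the restriction of a harmonic polynomial $H$ of degree $\ell\ge1$. Then $X_if=\partial_iH-\ell\theta_iH$ has components of degrees $\ell\pm1$ only. The component of degree $\ell-1$ of $\theta_iH$ is $\partial_iH/(2\ell+N-2)$, so that of $X_if$ is $c^-_\ell\,\partial_iH$, where
\[
c_\ell^-=\frac{\ell+N-2}{2\ell+N-2},\qquad c_\ell^+=1-c_\ell^- .
\]
In $L^2(\Sp)$ we have $\sum\|\partial_iH\|^2=\ell(2\ell+N-2)\|f\|^2$ and $\sum\|X_if\|^2=\ell(\ell+N-2)\|f\|^2$. The degrees $\ell\pm1$ therefore carry the fractions $c_\ell^\pm$ of the last sum. For general $f$ we conclude that
\begin{equation}\label{second}
\frac12\sum_i\frac{d^2}{dt^2}\Big|_{t=0}\|f\circ\Phi_{t,e_i}\|_\tau^2=-\sum_{\ell\ge1}\ell(\ell+N-2)\,D_\ell(\tau)\,\|f_\ell\|^2,
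\end{equation}
where $D_\ell=P_\ell-c_\ell^+P_{\ell+1}-c_\ell^-P_{\ell-1}$.

\smallskip
(ii) We check that $D_\ell>0$. Let $a=\ell+N/2-1\ge s+1/2$ and $z=a+i\tau$. Since $c_\ell^+-c_\ell^-=-(N-2)/(2a)$,
\[
c_\ell^+|z+s|^2+c_\ell^-|z-s|^2=|z|^2+s^2-s(N-2).
\]
Lemma \ref{gamma} now gives
\begin{equation}\label{Dpos}
D_\ell=Q(a)\Big(\frac{p(a)}{Q(a)}-|z|^2-s^2+s(N-2)\Big)>s(N-1-2s)\,Q(a)\ge0 .
\end{equation}

(iii) Let $G$ be the connected conformal group of $\Sp$. The function $g\mapsto\|f\circ g\|_\tau^2$ is defined on the hyperbolic space $G/SO(N)$, where the curves $t\mapsto g\circ\Phi_{t,e}$ are the unit speed geodesics issuing from $g$. By \eqref{second} and \eqref{Dpos}, applied to $f\circ g$, this function is superharmonic. The mean value inequality gives
\[
\int\|f\circ\Phi_{t,e}\|_\tau^2\,de\le\|f\|_\tau^2 .
\]
The left side is again an $O(N)$-invariant form, say $\sum M_\ell(t,\tau)\|f_\ell\|^2$. So $M_\ell\le P_\ell$ and $M_0=P_0$. By \eqref{second}, for fixed $\ell\ge1$ and $\tau$,
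\[
P_\ell(\tau)-M_\ell(t,\tau)=\frac{t^2}N\,\ell(\ell+N-2)\,D_\ell(\tau)+o(t^2).
\]
From \eqref{mellin} and Fatou's lemma, the lower limit in the statement is at least
\[
\frac1N\int_\R\sum_{\ell\ge1}\ell(\ell+N-2)\,D_\ell(\tau)\,\|\tilde u_\ell(\tau)\|^2\,d\tau .
\]
This is positive unless $u$ is radial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{symm} for $N\ge2s+1$]
Let $u$ be a normalized extremal. The function $y\mapsto\int(|x-y|-|x|)\,|u|^q\,dx$ is $C^1$ and tends to $+\infty$ at infinity. Taking a minimum point as origin, we have
\begin{equation}\label{centre}
\int_{\R^N}\frac x{|x|}\,|u|^q\,dx=0 .
\end{equation}
The Jacobian $J_{t,e}(\theta)$ of $\Phi_{t,e}^{-1}$ depends only on $t$ and $e\cdot\theta$, and has mean one in $\theta$. Hence it has mean one in $e$ as well. Moreover $J_{t,e}=1+(N-1)t\,e\cdot\theta+O(t^2)$. Therefore the quantities
\[
m=\|u_{t,e}\|_q^q=\int|u|^qJ_{t,e}\,dx,\qquad \alpha=|S(u_{t,e})|=\int_{S(u)}J_{t,e}\,dx
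\]
both have mean one in $e$. They satisfy $\alpha=1+O(t)$ and, by \eqref{centre}, $m=1+O(t^2)$, uniformly in $e$. From \eqref{K} and the convexity of $\alpha\mapsto\alpha^{-\gamma}$,
\[
[u_{t,e}]_s^2\ge Km^{2/q}\big(1-\gamma(\alpha-1)\big)=K\Big(1+\frac2q(m-1)-\gamma(\alpha-1)+O(t^3)\Big).
\]
Averaging, $\int[u_{t,e}]_s^2\,de\ge[u]_s^2+O(t^3)$. By Proposition \ref{moebius}, $u$ is radial.
\end{proof}

\subsection{Dimensions two and three: stretching and folding}

In these dimensions the previous maps can increase the energy, and we use contracting maps instead. Let $(\rho,\vartheta)$ be polar coordinates in the $(x_1,x_2)$ plane, and $\Sigma=\{\rho=0\}$. Leaving the other variables unchanged, define
\[
T_ju(\vartheta)=u\Big(\frac{j\pi}2+\frac{|\vartheta|}2\Big),\qquad|\vartheta|\le\pi,\quad j=0,1,2,3 .
\]
The function $T_ju$ has a crease along $\{x_2=0\}$. The point is that stretching the angle saves more energy than the crease costs.

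\begin{proposition}\label{fold}
Let $N\in\{2,3\}$, $1<s\le11/10$ and $u\in H^s(\R^N)$. Then $T_ju\in H^s(\R^N)$ and
\[
\frac14\sum_{j=0}^3[T_ju]_s^2\le[u]_s^2,
\]
with equality only if $u$ does not depend on $\vartheta$.
\end{proposition}

\begin{proof}
(i) Fix $\tau$ and put $\beta=s-1$, $F_k=p(|k|,\tau)-p(0,\tau)$. For a function $f=\sum f_ke^{ik\vartheta}$ on the circle, Lemmas \ref{planar} and \ref{sine} give
\begin{equation}\label{circle}
\frac14\sum_j\sum_kF_k|(T_jf)_k|^2\le\frac{1+2\beta}{1-2\beta}\cdot\frac9{16}\sum_kF_k|f_k|^2\le\frac{27}{32}\sum_kF_k|f_k|^2 .
\end{equation}
On the other hand, $\frac14\sum_j\sum_k|(T_jf)_k|^2=\sum_k|f_k|^2$.

\smallskip
(ii) Let $Z$ be the subspace of $H^s(\R^N)$ of functions with zero mean in $\vartheta$. Its subspace $Z_0=Z\cap C_c^\infty(\R^N\setminus\Sigma)$ is dense. Indeed, $Z\cap C_c^\infty(\R^N)$ is dense, and its elements vanish on $\Sigma$. If such an element is multiplied by a cutoff $\chi(\rho/\varepsilon)$ equal to one near $\Sigma$, the product is $O(\varepsilon)$ in $H^1$ and $O(1)$ in $H^2$, hence $O(\varepsilon^{2-s})$ in $H^s$.

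Let $w\in Z_0$. We apply formula \eqref{axial} of Appendix II to $w$ and to the partial Fourier sums of $T_jw$ in $\vartheta$. The transform $\mathcal F$ in that formula commutes with $T_j$. Writing $p(|k|)=p(0)+F_k$ and using step (i), we see that these sums converge in $H^s$ and that
\begin{equation}\label{gain}
\frac14\sum_j[T_jw]_s^2\le[w]_s^2-\frac5{32}\,\mathcal G(w),\qquad
\mathcal G(w)=2\pi\int_Y\sum_{k\ne0}F_k|\mathcal Fw_k|^2 .
\end{equation}
By \eqref{axial}, the map $w\mapsto(\sqrt{2\pi p(|k|)}\,\mathcal Fw_k)_{k\ne0}$ extends to $Z$ as an isometry for $[\,\cdot\,]_s$. Moreover $0<F_k\le p(|k|)$ for $k\ne0$. So \eqref{gain} extends to $Z$, and $\mathcal G(w)>0$ for $0\ne w\in Z$.

\smallskip
(iii) Write $u=\bar u+w$, with $\bar u$ independent of $\vartheta$ and $w\in Z$. Then $T_ju=\bar u+T_jw$. Both $w$ and $\sum_jT_jw$ have zero mean in $\vartheta$, so they are orthogonal to $\bar u$ for the energy. The result follows from \eqref{gain}.
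\end{proof}

\begin{proof}[Proof of Theorem \ref{symm} for $N=2,3$]
Let $u$ be a normalized extremal. Any integrable density in the plane is divided into four equal parts by two perpendicular lines. (For a positive density, take the halving lines in two perpendicular directions and turn the pair through a right angle; the general case follows by approximation.) We apply this to $|u|^q$, integrated in $x_3$ if $N=3$, and take the two lines as coordinate axes. Then $\|T_ju\|_q=1$ for each $j$, and the four numbers $|S(T_ju)|$ have mean one. By \eqref{K} and Jensen's inequality,
\[
\frac14\sum_j[T_ju]_s^2\ge\frac K4\sum_j|S(T_ju)|^{-\gamma}\ge K=[u]_s^2 .
\]
Proposition \ref{fold} shows that $u$ does not depend on $\vartheta$. This settles the case $N=2$.

If $N=3$, the direction of $x_3$ was arbitrary, so $u$ has two nonparallel axes of rotational symmetry. The maximum points of $u^2*e^{-|x|^2}$ form a compact set invariant under both groups of rotations. The centre of the smallest ball containing this set lies on both axes. The two groups then generate all rotations about that point.
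\end{proof}

\section{Application: the Faber--Krahn inequality}

\begin{theorem}\label{FK}
Let $\sigma>2$ and $N$ satisfy \eqref{range}, and let $1\le q<q_*$. For every measurable $\Omega\subset\R^N$ with $0<|\Omega|<\infty$,
\begin{equation}\label{FKI}
\Lambda_q(\Omega)\ge\Lambda_q(\Omega^\#).
\end{equation}
In particular, balls minimize the first eigenvalue of the restricted fractional Laplacian of order $\sigma$ at given volume. If equality holds, then $\Omega$ is a ball up to a null set, and every minimizer in \eqref{Lq} is rearranged up to translation and sign.
\end{theorem}

\begin{proof}
Let $u$ be any extremal; one exists by Proposition \ref{existence}. By Theorem \ref{symm} we may assume that it is radial. Let $|B_R|=|S(u)|$ and let $v$ be given by Theorem \ref{radthm}. Then
\[
K\le|B_R|^\gamma\Lambda_q(B_R)\le\frac{[v]_s^2\,|B_R|^\gamma}{\|v\|_q^2}\le\frac{[u]_s^2\,|S(u)|^\gamma}{\|u\|_q^2}=K .
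\]
Thus balls attain the second infimum in \eqref{K}, which is \eqref{FKI}.

\smallskip\noindent{\sl The case of equality.}
The same chain gives $[v]_s=[u]_s$ and $\|v\|_q=\|u\|_q$. By the last part of Theorem \ref{radthm}, $S(u)=B_R$ and $|u|=v>0$ in $B_R$. Since $u$ is continuous away from the origin, $u=\pm v$. Now suppose that equality holds in \eqref{FKI}. Any minimizer $u$ for $\Lambda_q(\Omega)$ is then an extremal with $|S(u)|=|\Omega|$. Hence $\Omega=S(u)$ is a ball up to a null set.
\end{proof}

\subsection{Optimal estimates for the parabolic problem}

In \cite{SVV} the FKI is deduced from a decay estimate. Here the implication runs in the other direction, and it also covers nonlinear equations. Let $\HH^*$ be the dual of $\HH(\Omega)$, with norm $\|\cdot\|_*$, so that $\mathcal L:\HH(\Omega)\to\HH^*$ is the Riesz isometry. Consider
\begin{equation}\label{fpme}
u_t+\mathcal L(|u|^{m-1}u)=0,\qquad m>0 .
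\end{equation}
By a strong solution we mean a function $u\in C([0,\infty);\HH^*)$, locally absolutely continuous for $t>0$, such that for a.e.\ $t$ we have $u(t)\in L^{m+1}(\Omega)$, $|u|^{m-1}u\in\HH(\Omega)$ and \eqref{fpme}.

\begin{theorem}
Assume $\sigma>2$, \eqref{range} and $q=(m+1)/m<q_*$, and put $\Lambda=\Lambda_q(\Omega^\#)$. Every strong solution satisfies $\|u(t)\|_*^2\le y(t)$, where
\[
y'=-2(\Lambda y)^{(m+1)/2},\qquad y(0)=\|u(0)\|_*^2 .
\]
Equality holds for suitable solutions in a ball. In particular, if $m<1$ the solution vanishes no later than the time $\|u(0)\|_*^{1-m}\Lambda^{-(m+1)/2}/(1-m)$, and this bound is optimal.
\end{theorem}

\begin{proof}
We have $\frac d{dt}\|u\|_*^2=-2\|u\|_{m+1}^{m+1}$. By duality and Theorem \ref{FK}, $\Lambda\|u\|_*^2\le\|u\|_{m+1}^2$. This gives the estimate. In a ball, a nonnegative minimizer $v$ with $\|v\|_q=1$ satisfies $\mathcal Lv=\Lambda v^{1/m}$. The separable solution $T(t)v^{1/m}$, with $T'=-\Lambda T^m$, gives equality.
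\end{proof}

\section{Appendices}

\noindent{\bf I. On a quotient of Gamma functions}

\begin{lemma}\label{gamma}
Let $s>1$, $\kappa=s(s-1)$, $a\ge s-1/2$ and $z=a+i\tau$. The functions \eqref{pQ} satisfy $Q(a)>0$ and
\[
p(a\pm1)=|z\pm s|^2Q(a),\qquad |z|^2-\kappa<\frac{p(a)}{Q(a)}<|z|^2+3\kappa .
\]
\end{lemma}

\begin{proof}
The identities come from $\Gamma(x+1)=x\Gamma(x)$. They show that $g=p/Q$ satisfies
\[
g(a)g(a+1)=|z+s|^2|z+1-s|^2=|z^2+z-\kappa|^2 .
\]
Put $h(a)=|z|^2-\kappa$, so that $h(a)\ge\tau^2+1/4$. Expanding the square,
\begin{equation}\label{gh}
g(a)g(a+1)=h(a)h(a+1)+\kappa(1+4\tau^2).
\end{equation}
For $r=g/h$, the product $r(a)r(a+1)$ is therefore strictly decreasing in $a$. This means that $r(a)>r(a+2)$. By Stirling's formula $r(a)\to1$ as $a\to\infty$, so $r>1$. Inserting $g(a+1)>h(a+1)$ in \eqref{gh} gives
\[
g(a)<h(a)+\frac{\kappa(1+4\tau^2)}{h(a+1)}\le h(a)+4\kappa .\qedhere
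\]
\end{proof}

\begin{lemma}\label{planar}
Let $s=1+\beta$, $0<\beta\le1/10$. For integers $1\le j\le k$ and all real $\tau$,
\[
1\le\frac{Q(k)}{Q(j)}\le\Big(\frac kj\Big)^{2\beta},\qquad
1-2\beta\le\frac{p(k)-p(0)}{s\,k^2Q(k)}\le1+2\beta .
\]
\end{lemma}

\begin{proof}
The integral formula for $\Gamma'/\Gamma$ gives
\[
\partial_a\log Q=\int_\R e^{-a|t|}\,\frac{\sinh\beta t}{\sinh t}\,\cos\tau t\,dt .
\]
This is at most $2\beta/a$, because $\sinh\beta t/\sinh t\le\beta$. It is nonnegative, because $e^{-a|t|}$ and $\sinh\beta t/\sinh t$ have positive Fourier transforms; the second one is $\pi\sin\pi\beta/(\cosh\pi\tau+\cos\pi\beta)$. This proves the first assertion.

Lemma \ref{gamma} with $a=j$ gives
\[
2j-1-2\beta<\frac{p(j)-p(j-1)}{s\,Q(j)}<2j-1+2\beta .
\]
We sum over $1\le j\le k$. The upper bound follows from $Q(j)\le Q(k)$. For the lower bound we use $Q(j)\ge(j/k)^{2\beta}Q(k)$ and
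\[
j^{2\beta}(2j-1-2\beta)\ge(1-2\beta)\big(j^{2+2\beta}-(j-1)^{2+2\beta}\big).
\]
This is an equality for $j=1$. For $j\ge2$, the last difference is at most $(1+\beta)j^{2\beta}(2j-1)$, and $(1-2\beta)(1+\beta)(2j-1)\le2j-1-2\beta$.
\end{proof}

\noindent{\bf II. On separation of variables around an axis}

\smallskip
The next formula expresses the conformal equivalence of $\R^N\setminus\Sigma$ with the product of a circle and a hyperbolic space; compare \cite{Ao}. We include a derivation for the orders that we need.

\begin{lemma}
Let $N\in\{2,3\}$ and $s>0$. There are a measure space $Y$, a real measurable function $\tau$ on $Y$, and a linear map $\mathcal F$ into $L^2(Y)$, acting on the variables other than $\vartheta$, such that
\begin{equation}\label{axial}
[u]_s^2=2\pi\int_Y\sum_{k\in\mathbb Z}p(|k|,\tau)\,|\mathcal Fu_k|^2
\end{equation}
for all $u=\sum u_ke^{ik\vartheta}\in C_c^\infty(\R^N\setminus\Sigma)$.
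\end{lemma}

\begin{proof}
If $N=2$ and $0<s<1$, this is \eqref{mellin}. Write each $|\Gamma|^2$ in \eqref{pQ} as a product of two Gamma functions. With $\rho^{1-s}u$ held fixed, both sides are then analytic in $s>0$, so the formula holds for all $s$.

If $N=3$, we take the Fourier transform in $x_3$ and rescale. It suffices to diagonalize $(1-\Delta)^s$ in the plane on functions $v=\rho^{s-1}w(\rho)e^{ik\vartheta}$, with $k\ge0$ and $w\in C_c^\infty(0,\infty)$. The Kontorovich--Lebedev transform
\[
\mathcal Kw(\tau)=\int_0^\infty w(\rho)K_{i\tau}(\rho)\,\frac{d\rho}\rho
\]
is an isometry from $L^2(d\rho/\rho)$ to $L^2(\nu)$, where $d\nu=2\pi^{-2}\tau\sinh(\pi\tau)\,d\tau$ on $(0,\infty)$; see \cite{Yak}. For $\lambda>-1$ and $b=(k+1+\lambda+i\tau)/2$ we have \cite[10.43.26]{DLMF}
\[
\int_0^\infty\rho^\lambda K_{i\tau}(\rho)J_k(\xi\rho)\,d\rho=\frac{2^{\lambda-1}\xi^k}{k!}\,|\Gamma(b)|^2\,{}_2F_1(b,\bar b;k+1;-\xi^2).
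\]
Take $0<s<1$ and $\lambda=\pm s$. By Euler's transformation, the hypergeometric function for $\lambda=s$ is $(1+\xi^2)^{-s}$ times the one for $\lambda=-s$. Parseval's formula in the plane then gives
\[
\big\langle(1-\Delta)^sv,\ \rho^{s-1}K_{i\tau}e^{ik\vartheta}\big\rangle=p(k,\tau)\,\big\langle v,\ \rho^{-s-1}K_{i\tau}e^{ik\vartheta}\big\rangle .
\]
For fixed $v$ both sides are analytic in $s$, so this holds for all $s>0$. It says that the radial factor of $\rho^{s+1}(1-\Delta)^sv$ has transform $p(k,\tau)\mathcal Kw$. Hence
\[
\langle(1-\Delta)^sv,v\rangle=2\pi\int_0^\infty p(k,\tau)\,|\mathcal Kw|^2\,d\nu .
\]
Thus \eqref{axial} holds with $Y=\R\times(0,\infty)$, the measure $d\zeta\,d\nu(\tau)$, and
\[
\mathcal Fu_k(\zeta,\tau)=\int_0^\infty\rho^{-s}\,\hat u_k(\rho,\zeta)\,K_{i\tau}(|\zeta|\rho)\,d\rho ,
\]
where the hat is the Fourier transform in $x_3$.
\end{proof}

\noindent{\bf III. On a weighted inequality for sine series}

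\smallskip
We compare a weighted operator with an unweighted isometry and estimate the difference by Schur's test. This is the usual way of treating Hilbert transforms with power weights.

\begin{lemma}\label{sine}
Let $0<\beta\le1/10$, and let $Q_k>0$ satisfy $1\le Q_k/Q_j\le(k/j)^{2\beta}$ for $1\le j\le k$. For every $f\in H^1(\mathbb S^1)$,
\[
\frac14\sum_{j=0}^3\sum_{k\ne0}k^2Q_{|k|}\,|(T_jf)_k|^2\le\frac9{16}\sum_{k\ne0}k^2Q_{|k|}\,|f_k|^2 .
\]
\end{lemma}

\begin{proof}
Let $g=f'$, and expand $g(j\pi/2+\varphi)=\sum_{n\ge1}c_{jn}\sqrt2\sin2n\varphi$ on $(0,\pi/2)$. Then $(T_jf)'=\frac12\sum_nc_{jn}\sqrt2\sin n\vartheta$, so the left side is $\frac1{16}\sum_{j,n}Q_n|c_{jn}|^2$. An integration gives
\[
c_{jn}=\sum_{k\ne0}i^{jk}a_{nk}g_k,\qquad
a_{nk}=\frac{2\sqrt2}\pi\,\frac{2n\,(1-(-1)^ni^k)}{4n^2-k^2}\quad\text{if }|k|\ne2n .
\]
Summation over $j$ separates the four residue classes of $k$ modulo $4$. By Parseval's formula, the matrix $(a_{nk})$ is an isometry of $\ell^2$ on each class. Put $w_k=Q_{|k|}^{1/2}$, and note that $w_n\le w_{2n}$. It is enough to show that on each class the matrix $(a_{nk}w_{2n}/w_k)$ has norm at most $3/2$. For this we prove that
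\[
B_{nk}=a_{nk}\,(w_{2n}/w_k-1)
\]
has norm at most $1/2$.

We have $|w_{2n}/w_k-1|\le|(2n/|k|)^\beta-1|$, and in particular $B_{nk}=0$ when $|k|=2n$. Consider the kernel
\[
H(x,y)=\frac4\pi\,\frac{x\,|(x/y)^\beta-1|}{|x^2-y^2|},
\]
where $x$ runs over the positive integers of one parity and $y$ over those of the other. In an odd class, $|k|$ takes each odd value once and $|B_{nk}|\le H(2n,|k|)$. In an even class, $k=\pm2l$ with $l\ge1$ of fixed parity. There $B_{nk}=0$ unless $n+l$ is odd, in which case $|B_{nk}|\le H(n,l)/\sqrt2$. Grouping the two signs by the Cauchy--Schwarz inequality, we find $\|B\|\le\|H\|$ in all cases.

Define
\[
G_1(t)=\frac4\pi\,\frac{t^{-\beta}-1}{\sqrt t\,(1-t^2)},\qquad G_2(t)=\frac4\pi\,\frac{t^\beta-1}{\sqrt t\,(t-1)} .
\]
They are convex on $(0,\infty)$. Indeed, they are products of positive, decreasing, convex functions, since
\[
\frac{t^\beta-1}{t-1}=\frac{\sin\pi\beta}\pi\int_0^\infty\frac{x^\beta\,dx}{(1+x)(t+x)} .
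\]
Our sums have step two, so the midpoint rule bounds them by integrals:
\begin{align*}
\sum_yH(x,y)\sqrt{\frac xy}&=\frac1x\sum_yG_1\Big(\frac yx\Big)\le\frac12\int_0^\infty G_1=\cot\Big(\frac\pi4-\frac{\pi\beta}2\Big)-1<0.38,\\
\sum_xH(x,y)\sqrt{\frac yx}&\le\frac1y\sum_xG_2\Big(\frac xy\Big)\le\frac12\int_0^\infty G_2=2\tan\pi\beta<0.65 .
\end{align*}
The integrals are evaluated with ${\rm p.v.}\int_0^\infty t^{\mu-1}(1-t)^{-1}dt=\pi\cot\pi\mu$, $0<\mu<1$. Schur's test gives $\|H\|^2\le0.38\cdot0.65<1/4$.
\end{proof}

\section{Comments and extensions}\label{comments}

\noindent$\bullet$ We have not proved the FKI for all orders. Theorem \ref{FK} leaves out $\sigma>11/5$ when $N=2,3$, and $\sigma>N-1$ when $N\ge4$. Sections \ref{exist} and \ref{radial} hold without these restrictions. In the remaining cases the inequality is therefore equivalent to the existence of one radial extremal for \eqref{K}.

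\medskip\noindent$\bullet$ The condition $N\ge\sigma+1$ is the exact limit of the conformal argument. By \eqref{gh}, $D_\ell(\tau)/Q\to s(N-1-2s)$ as $\ell\to\infty$ for fixed $\tau$, so Proposition \ref{moebius} is false below it. The number $11/5$ is not optimal for the folding argument. That argument cannot reach $\sigma=3$, however, since a crease then has infinite energy.

\medskip\noindent$\bullet$ The choice of origin balances a single integral, here $\int|u|^q$. This is why we get sharp results for each $L^q$ norm, but not a comparison of concentrations like the one in \cite{SVV}. Theorem \ref{radthm} gives such a comparison, even pointwise, for radial functions. We do not know whether a general $u$ with $|S(u)|<\infty$ is less concentrated than some rearranged $v\in\HH(S(u)^\#)$ with $[v]_s\le[u]_s$.

\noindent\textit{Mathematics Subject Classification.} 35P15, 35R11, 35B06, 49Q10.

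\noindent\textit{Keywords and phrases.} Symmetrization, higher-order fractional Laplacian, Faber--Krahn inequality, sharp Sobolev constants.

\end{document}
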